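\documentclass[10pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Stable absolutely continuous spectrum over an analytic weakly mixing diffeomorphism, with applications to the Kotani--Last conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
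\maketitle

\begin{abstract}
\noindent
We study discrete Schr\"odinger operators with potentials $v(T^nx)$. The Kotani--Last conjecture predicted that absolutely continuous spectrum forces such potentials to be almost periodic. Avila disproved it by constructing a continuous sampling function together with the dynamics. We show that the conjecture also fails in the real-analytic category, and that it fails on an open set of sampling functions. We construct one real-analytic, area-preserving, uniquely ergodic, weakly mixing diffeomorphism $T$ of the two-torus over which every small $v\in C^r$, $r>2$, produces absolutely continuous spectrum at every phase. The absolutely continuous part carries almost all of the spectral mass. For a generic $v\in C^3$ of any size, the transfer matrices are bounded at almost every energy where the Lyapunov exponent vanishes. The proof averages the transfer matrices over a slow two-frequency drift, uniformly in $v$, inside an Anosov--Katok construction.
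\end{abstract}

\section{Introduction}
\subsection{Main results}
Consider on $\ell^2(\Z)$ the operators
\begin{equation}\label{eq_H}
(H_xu)_n=u_{n+1}+u_{n-1}+v(T^nx)u_n,\qquad x\in\T^2=\R^2/\Z^2,
\end{equation}
where $T$ is an ergodic area-preserving homeomorphism and the sampling function $v$ is real and continuous. The transfer matrices at energy $E$ are
\[
A_k(E,x)=A(E,T^{k-1}x)\cdots A(E,x),\qquad
A(E,x)=\begin{bmatrix}E-v(x)&-1\\1&0\end{bmatrix},
\]
and the Lyapunov exponent is $L(E)=\lim_k\frac1k\int\log\|A_k(E,x)\|\,dx$. Put
\[
Z(v)=\{E\in\R:L(E)=0\},\qquad
\cB(v)=\Big\{E\in\R:\sup_{k\ge1,\,x\in\T^2}\|A_k(E,x)\|<\infty\Big\}\subset Z(v).
\]
For almost every $x$, the set $Z(v)$ is an essential support of the absolutely continuous (a.c.) spectrum of $H_x$ \cite{Ko,Si}. We write $|\cdot|$ for Lebesgue measure on $\R$.

The Kotani--Last conjecture stated that an ergodic potential with a.c.\ spectrum is almost periodic; see \cite{Da}. In particular, over a weakly mixing system only constant sampling functions should give a.c.\ spectrum. Avila \cite{Av} found a counterexample in the continuous category. Two weaker forms of the conjecture are then natural. It might hold when the dynamics and the sampling function are smooth or analytic. Failing that, it might hold for typical smooth sampling functions over a given smooth system. To our knowledge, neither form has been decided for discrete Schr\"odinger operators. Our purpose is to disprove both.

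\begin{Theorem}\label{thm_small}
There is a real-analytic, area-preserving, minimal, uniquely ergodic and weakly mixing diffeomorphism $T$ of $\T^2$ with the following property. For all $r>2$, $K>0$ and $\epsilon\in(0,1)$ there is $\delta>0$ such that, if $\|v\|_{C^r}\le K$ and $\|v\|_\infty\le\delta$, then
\begin{itemize}
\item[(i)] $|(-2,2)\setminus\cB(v)|<\epsilon$;
\item[(ii)] for every $x$, the a.c.\ part of the spectral measure of $H_x$ at the site $0$ has mass greater than $1-\epsilon$.
\end{itemize}
If $v$ is not constant, none of the potentials $n\mapsto v(T^nx)$ is almost periodic, even in the sense of Besicovitch.
\end{Theorem}

The diffeomorphism is chosen before the sampling function. The counterexamples therefore fill a ball of $C^r(\T^2)$, apart from the constants, and they include all small multiples of every non-constant analytic function.

The same construction gives information on sampling functions that are not small. Let
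\[
I(v)=\{E:\max v-2<E<\min v+2\}.
\]

\begin{Theorem}\label{thm_large}
Let $\cK$ be a bounded subset of $C^{r_0}(\T^2)$ for some $r_0>2$, and let $\epsilon_*>0$. The diffeomorphism of Theorem \ref{thm_small} can be chosen so that, in addition,
\begin{itemize}
\item[(i)] $|Z(v)\setminus\cB(v)|=0$ for every $v$ in a dense $G_\delta$ subset of $C^3(\T^2)$;
\item[(ii)] $|Z(v)\,\triangle\,I(v)|\le2\epsilon_*$ for every $v\in\cK$.
\end{itemize}
\end{Theorem}

We do not prove that the spectrum is purely absolutely continuous, and we do not know whether weak mixing can be replaced by mixing in Theorem \ref{thm_small}.

Section \ref{sec_theory} proves the averaging estimate and constructs $T$. Sections \ref{sec_small} and \ref{sec_large} apply the construction to (i) small sampling functions and (ii) sampling functions of arbitrary size.

\subsection{The cosine potential}
Take $v(x_1,x_2)=2\lambda\cos2\pi x_1$. Over a minimal translation, \eqref{eq_H} is the almost Mathieu operator, for which $|Z(v)|=\max(0,4-4|\lambda|)$; see \cite{Da}. Theorem \ref{thm_large} gives an analytic weakly mixing $T$ for which this formula holds up to $2\epsilon_*$ on any prescribed bounded range of $\lambda$. In particular, there is a.c.\ spectrum for $|\lambda|<1-\epsilon_*/2$. By Theorem \ref{thm_small}, $|Z(v)|\to4$ as $\lambda\to0$ with $T$ fixed.

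\subsection{Relation with earlier counterexamples}
The closest earlier result is \cite[Theorem 2]{Av}. It provides a weakly mixing, uniquely ergodic homeomorphism and one non-constant continuous sampling function with a.c.\ spectrum. Avila also treats the continuum, where his example has purely a.c.\ spectrum. Volberg and Yuditskii \cite{VY} obtained counterexamples for Jacobi matrices by inverse spectral theory, and Damanik and Yuditskii \cite{DY} did so for continuum Schr\"odinger operators. You and Zhou \cite{YZ} gave short continuum examples based on reducibility. Dirac operators are treated in \cite{DELL}. What Theorem \ref{thm_small} adds on the lattice is analyticity, together with stability under arbitrary small smooth perturbations of $v$.

Some smoothness is necessary for stability. By a theorem of Avila and Damanik \cite{AD}, a generic continuous sampling function over our $T$ gives no a.c.\ spectrum.

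\subsection{Relation with averaging and KAM theory}
Theorem \ref{thm_small}(i) is an analogue of the Dinaburg--Sinai theorem \cite{DS} for a base system without non-constant eigenfunctions. Over circle rotations, that theorem holds with no arithmetic condition, by Avila, Fayad and Krikorian \cite{AFK} in the analytic case and by Argentieri and Fayad \cite{AF} in finite smoothness. Theorem \ref{thm_large}(i) is a generic version of the almost sure dichotomy of \cite{AFK}. With two frequencies, some restriction on the base is needed even for translations; see \cite{HWZ}.

Our averaging step uses the repeated conjugation of slowly varying elliptic matrices, due to Fayad and Krikorian \cite{FK}. We then exclude resonant energies, as in the slow deformation argument of \cite{Av}. We need a version with two slow variables that is uniform on H\"older balls, and we prove it in full. For one frequency and analytic $v$, Jitomirskaya, Li and Shao \cite{JLS} recently proved continuity in measure of the intersection spectrum, also at rational frequencies.

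\subsection{Other related work}
The diffeomorphism is built by the method of Anosov and Katok \cite{AK}. Trigonometric shears were used to produce analytic weakly mixing maps of $\T^2$ by Fayad and Saprykina \cite{FS}. The link between this method and averaging is that a change of conjugacy leaves the periodic approximant, and hence all of its operators, unchanged.

In the opposite direction, Chaika, Damanik and Kr\"uger \cite{CDK} found interval exchanges for which every non-constant continuous sampling function gives singular spectrum. Fayad and Qu \cite{FQ} constructed smooth mixing systems for which H\"older potentials almost surely have no eigenvalues.

\section{Theory}\label{sec_theory}
\subsection{Periodic structure}
Let $\cD$ be the group of area-preserving diffeomorphisms $g$ of $\T^2$ such that $g$ and $g^{-1}$ have lifts of the form $\id+\phi$, with $\phi$ real entire and $\Z^2$-periodic. We work with fixed, mutually inverse lifts and put
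\[
d_\rho(g,\tilde g)=\sup_{z\in\mathbb{C}^2,\ |\im z|\le\rho}\big(|g(z)-\tilde g(z)|+|g^{-1}(z)-\tilde g^{-1}(z)|\big).
\]
The uniform distance between maps of $\T^2$ is denoted by $\dist$, and $\tau_\alpha(x)=x+\alpha$. For fixed $\Phi\in\cD$, the map $\alpha\mapsto\Phi\tau_\alpha\Phi^{-1}$ is continuous for every $d_\rho$.

The group $SL(2,\R)$ acts on the upper half-plane $\mathbb{H}$ by isometries of the hyperbolic distance $d_{\mathbb H}$. A matrix $M$ is elliptic if $|\tr M|<2$. It then has a unique fixed point $z(M)\in\mathbb{H}$. With $R_\theta$ the rotation by $\theta$, we have
\begin{equation}\label{eq_elliptic}
M=B(M)R_{\Theta(M)}B(M)^{-1},\qquad B(M)=P(z(M)),\qquad
P(z)=\frac1{\sqrt{\im z}}\begin{bmatrix}\im z&\re z\\0&1\end{bmatrix},
\end{equation}
where $0<|\Theta(M)|<\pi$. The functions $z$, $B$, $\Theta$ are real-analytic on the set of elliptic matrices. Also $P(z)\cdot i=z$, and $B(R_\theta)=I$ for $0<|\theta|<\pi$.

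\begin{Definition}[Periodic model]\label{def_model}
A periodic model is a map $g=\Phi\tau_\alpha\Phi^{-1}$ with $\Phi\in\cD$ and $\alpha\in\mathbb{Q}^2$. Its period $q$ is the order of $\alpha$ in $\T^2$. Forming the transfer matrices over $g$, let $\Delta(E,x)=\tr A_q(E,x)$ and
\[
S(g,v)=\{E:\max_x|\Delta(E,x)|<2\}.
\]
For $E\in S(g,v)$ let $m_g(E,x)=z(A_q(E,x))$. We call $v$ regular for $g$ if $\max_x|\Delta(E,x)|=2$ for only finitely many $E$.
\end{Definition}

These objects depend on $g$ and $v$, but not on the choice of $\Phi$. Since $g^q=\id$, we have $A_q(E,gx)=A(E,x)A_q(E,x)A(E,x)^{-1}$. Therefore
\begin{equation}\label{eq_invariant}
A(E,x)\cdot m_g(E,x)=m_g(E,gx).
\end{equation}

We recall the following from Floquet theory \cite[Chapter 7]{Te}. For fixed $x$, the set $\{|\Delta(\cdot,x)|<2\}$ consists of $q$ intervals $(a_j(x),b_j(x))$ with $b_j\le a_{j+1}$, and its closure is the spectrum. The endpoints are the roots of $\Delta^2-4$, counted with multiplicity, and are continuous in $x$. On the $j$-th interval, $\vartheta=\arccos(\Delta/2)$ is a diffeomorphism onto $(0,\pi)$. Its inverse is the $j$-th eigenvalue of the Hermitian operator
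\[
u\mapsto\big(e^{i\vartheta/q}u_{n+1}+e^{-i\vartheta/q}u_{n-1}+v(g^nx)u_n\big)_n\quad\text{on }\ell^2(\Z/q\Z).
\]
This operator is $2/q$-Lipschitz in $\vartheta$, so
\begin{equation}\label{eq_twist}
|\partial_E\vartheta|\ge q/2 .
\end{equation}

\begin{Lemma}\label{lem_bands}
Let $0<\sigma<\pi/2$. Apart from a set of measure at most $4\sigma$, the set $S(g,v)$ is a union of at most $q$ compact intervals on which $\max_x|\Delta(E,x)|\le2\cos\sigma$.
\end{Lemma}

\begin{proof}
If $E\in S(g,v)$, the disjoint open sets $\{x:a_j(x)<E<b_j(x)\}$ cover $\T^2$. By connectedness, one of them is all of $\T^2$. Hence $S(g,v)=\bigcup_j(\max a_j,\min b_j)$, where some intervals may be empty. Remove a piece of length $2\sigma/q$ from both ends of each interval. On what remains, \eqref{eq_twist} gives $\sigma\le\vartheta\le\pi-\sigma$ for all $x$.
\end{proof}

\begin{Lemma}\label{lem_regular}
The functions that are regular for a given periodic model $g$ are dense in $C^3(\T^2)$. Every continuous function is regular for $g=\id$, and $S(\id,v)=I(v)$.
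\end{Lemma}

\begin{proof}
For $g=\id$ we have $\Delta=E-v(x)$, which gives the last two claims.

In general, the discriminant of the polynomial $E\mapsto\Delta^2-4$ is a polynomial in the $q$ values of the potential. It is nonzero exactly when all gaps $(b_j,a_{j+1})$ are open. It does not vanish identically, as the values $10,20,\dots,10q$ show. Fix $x_0$. Its orbit has $q$ distinct points, at which trigonometric polynomials take arbitrary values. So the trigonometric polynomials $v$ with all gaps open at $x_0$ are dense in $C^3$. We show that they are regular.

Suppose $\max_x|\Delta(E,x)|=2$. Then $E$ belongs to the spectrum for every $x$, and is one of the endpoints for some $x$. If that endpoint is $a_1$ or $b_q$, then $E=\max a_1$ or $E=\min b_q$. Otherwise it is $b_j$ or $a_{j+1}$ with $1\le j<q$. Put $c_j=(b_j+a_{j+1})/2$.

If $E<\min c_j$, then $E\le b_j(x)$ for all $x$, and so $E=\min b_j$. Likewise, $E>\max c_j$ forces $E=\max a_{j+1}$. In the remaining case, join $x_0$ by two fixed line segments to a minimum and a maximum point of $c_j$. Then $E=c_j(x)$ for some $x$ on these segments, and the $j$-th gap must be closed at $x$. The discriminant is analytic along each segment and nonzero at $x_0$. There are thus only finitely many such $x$.
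\end{proof}

\subsection{Preparatory analysis}\label{sec_prep}
Take a potential on $\Z$ bounded by $\Lambda-2$, with operator $H$ and Green function $F(z)=\langle\delta_0,(H-z)^{-1}\delta_0\rangle$. Put $\xi(t)=\frac1\pi\arg F(t+i0)\in[0,1]$. The exponential Herglotz representation \cite[Appendix B]{Te} reads
\begin{equation}\label{eq_xi}
F(z)=\frac1{\Lambda-z}\exp\int_{-\Lambda}^{\Lambda}\frac{\xi(t)}{t-z}\,dt,\qquad\im z>0.
\end{equation}
Almost everywhere off the spectrum we have $\xi\in\{0,1\}$. Moreover, $\xi=0$ below the spectrum and $\xi=1$ above it. If potentials bounded by $\Lambda-2$ converge pointwise, their Green functions converge. By uniqueness in \eqref{eq_xi}, their $\xi$-functions then converge weakly in $L^2(-\Lambda,\Lambda)$.

We use Kotani's theorem \cite{Ko,Si} in the following form: if $T$ is ergodic, then for almost every $x$ the Green function of \eqref{eq_H} satisfies $\re F_x(E+i0)=0$ for almost every $E\in Z(v)$. Sets of full area are dense and $\xi_x$ is weakly continuous in $x$. Hence
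\begin{equation}\label{eq_kotani}
\xi_x=1/2\quad\text{almost everywhere on }Z(v),\text{ for every }x\in\T^2 .
\end{equation}

\begin{Lemma}\label{lem_upper}
Let $v_0$ be regular for the periodic model $g$, and let $\epsilon>0$. There is $\kappa>0$ such that $|Z(v)\setminus S(g,v)|<\epsilon$ whenever $\|v-v_0\|_\infty<\kappa$ and $Z(v)$ is formed over an ergodic area-preserving homeomorphism $T$ with $\dist(T,g)<\kappa$.
\end{Lemma}

\begin{proof}
Take such homeomorphisms $T^{(j)}\to g$ and functions $v_j\to v_0$, both uniformly, and let $Z_j$ be the corresponding sets. All potentials are bounded by some $\Lambda-3$, so $Z_j\subset(-\Lambda,\Lambda)$.

Fix $x$. The potentials $v_j((T^{(j)})^nx)$ converge pointwise to $v_0(g^nx)$, so their $\xi$-functions $\xi^{(j)}$ converge weakly to the function $\xi$ of the limit. Let
\[
O_x=\{E\in(-\Lambda,\Lambda):|\Delta(E,x)|>2\},
\]
with $\Delta$ formed from $(g,v_0)$. On $O_x$ we have $\xi\in\{0,1\}$ almost everywhere. Since $0\le\xi^{(j)}\le1$, it follows that $\int_{O_x}|\xi^{(j)}-\xi|\to0$. By \eqref{eq_kotani}, $|Z_j\cap O_x|\to0$.

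Finitely many of the open sets $O_x$ cover their union up to arbitrarily small measure. By regularity, this union is $(-\Lambda,\Lambda)\setminus S(g,v_0)$ up to a finite set. Thus $|Z_j\setminus S(g,v_0)|\to0$. Finally, each $E\in S(g,v_0)$ lies in $S(g,v_j)$ for large $j$, so $|S(g,v_0)\setminus S(g,v_j)|\to0$.
\end{proof}

The next lemma supplies the conjugacies that produce weak mixing. Inner products are taken in $L^2(\T^2)$.

\begin{Lemma}\label{lem_shear}
Let $\Phi\in\cD$, $q\ge1$, $\epsilon>0$ and $t=(0,\frac1{2q})$. Let $\psi_1,\dots,\psi_n\in L^2(\T^2)$ have mean zero. There is $h\in\cD$, commuting with $\tau_\alpha$ for all $\alpha\in q^{-1}\Z^2$, such that
\[
\big|\big\langle\psi_i\circ(\Phi h)\tau_t(\Phi h)^{-1},\psi_i\big\rangle\big|<\epsilon,\qquad i=1,\dots,n.
\]
\end{Lemma}

\begin{proof}
We take $h=U_bV_a$, where
\[
U_b(x)=(x_1,\ x_2+b\sin2\pi qx_1),\qquad V_a(x)=(x_1+a\sin2\pi qx_2,\ x_2).
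\]
Both shears belong to $\cD$ and commute with the required translations. Splitting $[0,1]$ into intervals where the sine is monotone, the Riemann--Lebesgue lemma gives, for every $k\in\Z$,
\begin{equation}\label{eq_RL}
\int_0^1e^{2\pi i(ks+c\sin2\pi qs)}\,ds\to0\qquad\text{as }|c|\to\infty.
\end{equation}

Let $\Pi$ denote averaging over $x_1$, and let $e_{k,l}=e^{2\pi i(kx_1+lx_2)}$. For $l=0$ and $k\ne0$ we have $\Pi(e_{k,l}\circ U_b)=0$. For $l\neq0$, \eqref{eq_RL} gives $\|\Pi(e_{k,l}\circ U_b)\|_2\to0$ as $b\to\infty$. By density, the same limit holds for every function of mean zero. Fix $b$ so that the functions $\chi_i=\psi_i\circ\Phi U_b$ satisfy $\|\Pi\chi_i\|_2^2<\epsilon$.

Next,
\[
V_a\tau_tV_a^{-1}(x)=\big(x_1-2a\sin2\pi qx_2,\ x_2+\tfrac1{2q}\big).
\]
Testing on characters and using \eqref{eq_RL}, we see that $\chi\circ V_a\tau_tV_a^{-1}\to(\Pi\chi)\circ\tau_t$ weakly as $a\to\infty$, for every $\chi\in L^2$. Since $\Phi U_b$ preserves area, the inner product in the statement equals $\langle\chi_i\circ V_a\tau_tV_a^{-1},\chi_i\rangle$. Its limit has modulus at most $\|\Pi\chi_i\|_2^2<\epsilon$, so any large $a$ works.
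\end{proof}

\subsection{Averaging over a slow drift}
Let $g=\Phi\tau_\alpha\Phi^{-1}$ have period $q$. For a positive multiple $N$ of $2q$, set
\begin{equation}\label{eq_drift}
\beta=\Big(\frac1{N+1},\frac1N\Big),\qquad Q=N(N+1),\qquad
\tilde\alpha=\alpha+\frac\beta q,\qquad\tilde g=\Phi\tau_{\tilde\alpha}\Phi^{-1}.
\end{equation}
By the Chinese remainder theorem, the points $j\beta$, $0\le j<Q$, run once through the grid
\[
\Gamma_N=\big(\tfrac1{N+1}\Z\times\tfrac1N\Z\big)/\Z^2 .
\]
Modulo $\Z^2$ we have $q\tilde\alpha=\beta$ and $Q\tilde\alpha=(0,1/q)$. The first identity shows that $Q$ divides the period of $\tilde g$. The second then shows that this period is $qQ$.

\begin{Proposition}[Persistence of the elliptic energies]\label{prop_avg}
Fix $\Phi$, $\alpha$, $r\in(2,3)$, $K>0$ and $\epsilon>0$. For all sufficiently large multiples $N$ of $2q$, the following holds. For each $v$ with $\|v\|_{C^r}\le K$ there is a Borel set $X$ with $|X|<\epsilon$ such that every $E\in S(g,v)\setminus X$ satisfies
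\[
E\in S(\tilde g,v)\qquad\text{and}\qquad\max_xd_{\mathbb H}\big(m_{\tilde g}(E,x),m_g(E,x)\big)<\epsilon .
\]
\end{Proposition}

\paragraph{Heuristic picture.}
Over one period of $\tilde g$ we multiply about $N^2$ elliptic matrices, and consecutive factors differ by $O(1/N)$. In a suitable moving frame, each factor is a rotation up to $O(N^{-r})$. The total angle is a Riemann sum over a shifted copy of $\Gamma_N$, so it is independent of the starting point up to $O(N^{2-r})$. Both accumulated errors are small when $r>2$. The product is then elliptic for all starting points at once, unless the total angle is close to $\pi\Z$.

\paragraph{Rigorous argument.}
\begin{proof}[Proof of Proposition \ref{prop_avg}]
Write $r=2+\gamma$ and assume $\epsilon<1$. Replacing $v$ by $v\circ\Phi$ and enlarging $K$, we may assume $\Phi=\id$. Apply Lemma \ref{lem_bands} with $\sigma=\epsilon/8$, and let $J$ be one of the resulting intervals. It suffices to remove a set of measure less than $\epsilon/(2q)$ from $J$. All constants $C$ and all lower bounds on $N$ below depend only on $q,\gamma,K,\epsilon$. In particular, they do not depend on $v$ or $J$.

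\medskip\noindent\emph{Step 1: norms.}
For a scalar or matrix function $a$ on $J\times\T^2$, put
\[
\|a\|_{(s)}=\sup_{E}\|a(E,\cdot)\|_{C^s}+\sup_{E\ne E'}\frac{\|a(E,\cdot)-a(E',\cdot)\|_{C^s}}{|E-E'|}.
\]
These norms are submultiplicative up to a constant. Writing $a^+(E,x)=a(E,x+\beta)$, we have
\begin{equation}\label{eq_shift}
\|a^+-a\|_{(s-1)}\le CN^{-1}\|a\|_{(s)}\quad(s=1+\gamma,\ 2+\gamma),\qquad
\|a^+-a\|_{(0)}\le CN^{-\gamma}\|a\|_{(\gamma)}.
\end{equation}

Composition with a smooth function $\Psi$ is Lipschitz on bounded sets for each of these norms. Indeed, it preserves bounded subsets of $C^s$, and $\Psi(a)-\Psi(b)=\Psi_1(a,b)(a-b)$ with $\Psi_1$ smooth. One use of this identity shows that composition preserves $\|\cdot\|_{(s)}$-bounded sets, and a second use gives the Lipschitz bound. This applies to $z$, $B$ and $\Theta$ on any fixed compact set of elliptic matrices, where they agree with smooth functions on $\R^4$.

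\medskip\noindent\emph{Step 2: the moving frame.}
Let $M_*$ and $M_0$ be the $q$-step transfer matrices over $\tau_\alpha$ and $\tau_{\tilde\alpha}$, respectively. Their entries are polynomials in $E$ and in $q$ translates of $v$, and $|E|\le2+\|v\|_\infty$ on $J$. Hence
\begin{equation}\label{eq_M0}
\|M_*\|_{(r)}+\|M_0\|_{(r)}\le C,\qquad\|M_0-M_*\|_{(0)}\le C/N .
\end{equation}
Since $|\tr M_*|\le2\cos\sigma$, for large $N$ the function $M_0$ takes values in a fixed compact set of elliptic matrices. For $j=0,1,2$ define successively
\[
B_j=B(M_j),\qquad\theta_j=\Theta(M_j),\qquad M_{j+1}=(B_j^+)^{-1}M_jB_j .
\]
By \eqref{eq_elliptic},
\[
M_{j+1}-R_{\theta_j}=(B_j^+)^{-1}(B_j-B_j^+)R_{\theta_j}.
\]
Start from $\|B_0\|_{(r)}+\|\theta_0\|_{(r)}\le C$. Use \eqref{eq_shift} to bound $M_{j+1}-R_{\theta_j}$, and then compare the values of $B$ and $\Theta$ at $M_{j+1}$ and at $R_{\theta_j}$. This gives, line by line,
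\begin{align}
\|M_1-R_{\theta_0}\|_{(1+\gamma)}&\le CN^{-1}, &
\|B_1-I\|_{(1+\gamma)}+\|\theta_1-\theta_0\|_{(1+\gamma)}&\le CN^{-1},\label{eq_one}\\
\|M_2-R_{\theta_1}\|_{(\gamma)}&\le CN^{-2}, &
\|B_2-I\|_{(\gamma)}+\|\theta_2-\theta_1\|_{(\gamma)}&\le CN^{-2},\label{eq_two}\\
\|M_3-R_{\theta_2}\|_{(0)}&\le CN^{-2-\gamma}.\label{eq_three}
\end{align}
The estimates on the left also keep $M_1$ and $M_2$ in a fixed compact set of elliptic matrices, so each step is well defined.

With $W=B_0B_1B_2$ we have $M_0=W^+M_3W^{-1}$. The transfer matrix over one period of $\tilde g$ is
\[
\tilde M(E,x)=M_0(E,x+(Q-1)\beta)\cdots M_0(E,x).
\]
Since $Q\beta\in\Z^2$, the conjugacies telescope. Rotations have norm one, and $(1+CN^{-2-\gamma})^Q-1\le CN^{-\gamma}$. So \eqref{eq_three} yields
\begin{equation}\label{eq_product}
\big\|W^{-1}\tilde MW-R_\Omega\big\|\le CN^{-\gamma},\qquad
\Omega(E,x)=\sum_{y\in\Gamma_N}\theta_2(E,x+y).
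\end{equation}

\medskip\noindent\emph{Step 3: the total angle.}
For $s\in\{\gamma,1+\gamma,2+\gamma\}$ and $a\in C^s(\T^2)$,
\begin{equation}\label{eq_quadrature}
\Big|\frac1Q\sum_{y\in\Gamma_N}a(x+y)-\int a\Big|\le CN^{-s}\|a\|_{C^s}.
\end{equation}
Indeed, the left side vanishes for trigonometric polynomials of degree less than $N$ in each variable. By Jackson's theorem, these approximate $a$ uniformly within $CN^{-s}\|a\|_{C^s}$.

Apply \eqref{eq_quadrature} to $\theta_0$, $\theta_1-\theta_0$ and $\theta_2-\theta_1$, with $s=2+\gamma$, $1+\gamma$ and $\gamma$, respectively. By \eqref{eq_one} and \eqref{eq_two}, each error is at most $CN^{-2-\gamma}$. Thus \eqref{eq_product} becomes
\begin{equation}\label{eq_effective}
\big\|W^{-1}\tilde MW-R_{Q\omega(E)}\big\|\le CN^{-\gamma},\qquad
\omega(E)=\int\theta_2(E,x)\,dx .
\end{equation}

\medskip\noindent\emph{Step 4: removing resonances.}
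By \eqref{eq_twist}, $|\partial_E\Theta(M_*)|\ge q/2$. This derivative is continuous on the connected set $J\times\T^2$, so it has constant sign. By \eqref{eq_M0}--\eqref{eq_two}, $\|\theta_2-\Theta(M_*)\|_{(0)}\le C/N$, and this norm includes the Lipschitz constant in $E$. For large $N$ we obtain
\[
\tfrac q4|E-E'|\le|\omega(E)-\omega(E')|\le C|E-E'|,\qquad E,E'\in J.
\]
Let $0<\eta<1$. The range of $Q\omega$ meets at most $CQ$ of the intervals $(k\pi-\eta,k\pi+\eta)$. The preimage of each has length at most $8\eta/(qQ)$. Remove these preimages from $J$. Their total measure is at most $C\eta$, and we fix $\eta$, independently of $N$ and $v$, so that this is less than $\epsilon/(2q)$.

For the remaining $E$, the matrix $R_{Q\omega(E)}$ lies in a fixed compact set of elliptic matrices and fixes $i$. For large $N$, \eqref{eq_effective} shows that $\tilde M(E,x)$ is elliptic for every $x$, and that $d_{\mathbb H}(z(\tilde M),W\cdot i)\le CN^{-\gamma}$. By \eqref{eq_one} and \eqref{eq_two}, $W\cdot i$ is within $C/N$ of $B_0\cdot i=z(M_0)$. By \eqref{eq_M0}, this point is within $C/N$ of $z(M_*)$. Since $m_{\tilde g}=z(\tilde M)$ and $m_g=z(M_*)$, the proposition follows.
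\end{proof}

\subsection{Construction of the diffeomorphism}\label{sec_construction}
Fix $\cK$ and $\epsilon_*$ as in Theorem \ref{thm_large}. For Theorem \ref{thm_small} alone, take $\cK=\{0\}$ and $\epsilon_*=1$. Choose $r_n\in(2,3)$ decreasing to $2$ and $K_n$ increasing to $\infty$ so that the balls
\[
\cK_n=\{v:\|v\|_{C^{r_n}}\le K_n\},\qquad n\ge1,
\]
increase and $\cK\subset\cK_1$. Every bounded subset of any $C^r$, $r>2$, lies in some $\cK_n$. Let $(\psi_i)$ be uniformly dense among the continuous complex functions of mean zero. Let $(\mathcal U_i)$ be a countable base of nonempty open sets of $C^3(\T^2)$.

We construct periodic models $T_n=\Phi_n\tau_{\alpha_n}\Phi_n^{-1}$, of periods $q_n$, and numbers $\kappa_n>0$. Start with $\Phi_0=\id$ and $\alpha_0=0$. The uniform closure of $\cK$ is compact. By Lemmas \ref{lem_regular} and \ref{lem_upper} and a finite covering, there is $\kappa_0>0$ such that
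\begin{equation}\label{eq_first}
|Z(v)\setminus I(v)|<\epsilon_*\qquad\text{for all }v\in\cK,
\end{equation}
over every ergodic area-preserving homeomorphism at distance less than $\kappa_0$ from the identity.

Suppose step $n-1$ is complete. Apply Lemma \ref{lem_shear} to $\Phi_{n-1}$, $q_{n-1}$ and $\psi_1,\dots,\psi_n$, with tolerance $1/n$. Call the resulting map $h_n$, and put $\Phi_n=\Phi_{n-1}h_n$. Since $h_n$ commutes with $\tau_{\alpha_{n-1}}$,
\[
T_{n-1}=\Phi_n\tau_{\alpha_{n-1}}\Phi_n^{-1}.
\]
Apply \eqref{eq_drift} to this representation of $T_{n-1}$, and set $\alpha_n=\tilde\alpha$ and $T_n=\tilde g$. We choose $N$ after $\Phi_n$, so large that the following hold.
\begin{itemize}
\item[(a)] $d_n(T_n,T_{n-1})<\kappa_{n-1}/2$.
\item[(b)] For some $p_n\ge1$ and all $i\le n$, we have $|\langle\psi_i\circ T_n^{p_n},\psi_i\rangle|<1/n$.
\item[(c)] For all $i\le n$, we have $\big\|q_n^{-1}\sum_{0\le k<q_n}\psi_i\circ T_n^k\big\|_\infty<1/n$.
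\item[(d)] The conclusion of Proposition \ref{prop_avg} holds for all $v\in\cK_n$, with $\epsilon=2^{-n}\epsilon_*$. We call the exceptional set $X_n(v)$.
\end{itemize}
Condition (a) holds for large $N$ because $\tilde\alpha\to\alpha_{n-1}$. For (b), the point $t=(0,1/(2q_{n-1}))$ lies in $\Gamma_N$, so it is a positive multiple of $\alpha_n$ modulo $\Z^2$, and Lemma \ref{lem_shear} applies. The average in (c) is a mean of $q_{n-1}$ Riemann sums of $\psi_i\circ\Phi_n$ over shifted copies of $\Gamma_N$. These tend uniformly to $\int\psi_i\circ\Phi_n=0$.

By Lemma \ref{lem_regular}, for each $i\le n$ we can pick $v_{n,i}\in\mathcal U_i$ that is regular for $T_n$. Finally, choose $0<\kappa_n<\kappa_{n-1}/2$ so small that:
\begin{itemize}
\item[(e)] the inequalities in (b) and (c) remain true when $T_n$ is replaced by any homeomorphism at distance less than $\kappa_n$ from it;
\item[(f)] for each $i\le n$, Lemma \ref{lem_upper} holds with $g=T_n$, $v_0=v_{n,i}$, $\epsilon=1/n$ and $\kappa=\kappa_n$.
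\end{itemize}
This completes step $n$.

\begin{Proposition}[The limit map]\label{prop_limit}
The maps $T_n$ converge to a minimal, uniquely ergodic and weakly mixing map $T\in\cD$. For every $n\ge0$ we have $\dist(T,T_n)<\kappa_n$ and
\begin{equation}\label{eq_main}
|S(T_n,v)\setminus\cB(v)|\le2^{-n}\epsilon_*\qquad\text{for all }v\in\cK_{n+1},
\end{equation}
where $\cB(v)$ is formed over $T$.
\end{Proposition}

\begin{proof}
By (a), the lifts of $T_n$ and $T_n^{-1}$ converge uniformly on every complex strip. The limits are entire and mutually inverse, and they preserve area on $\T^2$. So $T\in\cD$, and $\dist(T,T_n)<\sum_{j\ge n}\kappa_j/2\le\kappa_n$. By (e), conditions (b) and (c) hold for $T$ and every $n$.

Integrating (c) against a $T$-invariant probability measure shows that this measure annihilates all $\psi_i$. It is therefore the area. Thus $T$ is uniquely ergodic, and it is minimal because area has full support.

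By (b) and density, $\langle\psi\circ T^{p_n},\psi\rangle\to0$ for every $\psi\in L^2$ of mean zero. For an eigenfunction, this quantity has modulus $\|\psi\|_2^2$. So all eigenfunctions are constant, and $T$ is weakly mixing.

Now let $v\in\cK_{n+1}$ and $E\in S(T_n,v)\setminus\bigcup_{j>n}X_j(v)$. The removed set has measure at most $2^{-n}\epsilon_*$. By (d) and induction, $E\in S(T_j,v)$ for all $j\ge n$, and the functions $m_{T_j}(E,\cdot)$ are uniformly Cauchy for $d_{\mathbb H}$. They converge to a continuous function $m:\T^2\to\mathbb{H}$. Passing to the limit in \eqref{eq_invariant} gives $A(E,x)\cdot m(x)=m(Tx)$. Consequently
\[
P(m(T^kx))^{-1}A_k(E,x)P(m(x))
\]
fixes $i$, and is therefore a rotation. Hence $\|A_k(E,x)\|\le\max_y\|P(m(y))\|^2$ for all $k$ and $x$. This means that $E\in\cB(v)$.
\end{proof}

\begin{Remark}
No bound on the conjugacies $\Phi_n$ is needed. They enter Proposition \ref{prop_avg} only through the norm of $v\circ\Phi_n$, and $N$ is chosen afterwards.
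\end{Remark}

\section{Application 1: Small sampling functions}\label{sec_small}

\begin{proof}[Proof of Theorem \ref{thm_small}]
Let $T$ be given by Proposition \ref{prop_limit}.

\medskip\noindent\emph{Bounded transfer matrices.}
Choose $n$ such that $\{\|v\|_{C^r}\le K\}\subset\cK_{n+1}$ and $2^{-n}\epsilon_*<\epsilon/2$. For $v=0$, the model $T_n$ has $\Delta(2\cos k,x)=2\cos q_nk$. So $S(T_n,0)$ is $(-2,2)$ with finitely many points removed. Take a compact subset of it with measure greater than $4-\epsilon/2$. By continuity of $\Delta$, this subset lies in $S(T_n,v)$ whenever $\|v\|_\infty$ is small enough. Now \eqref{eq_main} gives (i).

\medskip\noindent\emph{The absolutely continuous mass.}
Put $\zeta=|(-2,2)\setminus\cB(v)|+2\delta$. By (i), $\zeta$ tends to $0$ with $\delta$, uniformly over the admissible $v$. Let $F_*$ and $\xi_*$ belong to the zero potential. On $(-2,2)$ we have $\xi_*=1/2$, and the free spectral density is
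\[
\rho_*(E)=\frac1\pi|F_*(E+i0)|=\frac1{\pi\sqrt{4-E^2}}.
\]

Fix any $x$. The difference $\xi_x-\xi_*$ vanishes outside $[-2-\delta,2+\delta]$. By \eqref{eq_kotani}, it also vanishes almost everywhere on $(-2,2)\cap\cB(v)$. Hence $\|\xi_x-\xi_*\|_2^2\le\zeta$. By \eqref{eq_xi}, for almost every $E$,
\[
\ell(E):=\log\left|\frac{F_x(E+i0)}{F_*(E+i0)}\right|=\mathrm{p.v.}\!\int\frac{\xi_x(t)-\xi_*(t)}{t-E}\,dt .
\]
The Hilbert transform is an isometry of $L^2(\R)$, so $\|\ell\|_2^2\le\pi^2\zeta$. By Chebyshev's inequality, the set
\[
Y=\{E\in(-2,2)\cap\cB(v):|\ell(E)|\le\zeta^{1/3}\}
\]
satisfies $|(-2,2)\setminus Y|\le\zeta+\pi^2\zeta^{1/3}$.

Almost everywhere on $Y$ the value $F_x(E+i0)$ is purely imaginary. The a.c.\ density there is thus $\pi^{-1}|F_x(E+i0)|=\rho_*e^{\ell}$. The integral of $\rho_*$ over a set of measure $s$ is at most $C\sqrt s$, with $C$ absolute. For $\zeta\le1$, the a.c.\ mass is therefore at least
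\[
e^{-\zeta^{1/3}}\int_Y\rho_*\ \ge\ 1-C'\zeta^{1/6},
\]
with $C'$ absolute. Decreasing $\delta$ gives (ii).

\medskip\noindent\emph{Absence of almost periodicity.}
Let $V(n)=v(T^nx)$. By unique ergodicity, for all $p,p'\in\Z$,
\[
\lim_{N\to\infty}\frac1{2N+1}\sum_{|n|\le N}|V(n+p)-V(n+p')|^2=\|v\circ T^p-v\circ T^{p'}\|_2^2 .
\]
Suppose $V$ is Besicovitch almost periodic, that is, a limit of trigonometric polynomials in the mean square seminorm. Then its translates are totally bounded for that seminorm. So the orbit $\{v_0\circ T^p\}$ of $v_0=v-\int v$ is relatively compact in $L^2$. By weak mixing, $v_0\circ T^p\to0$ weakly along some sequence, and by compactness this convergence holds in norm. Hence $v_0=0$, and $v$ is constant.
\end{proof}

\section{Application 2: Sampling functions of arbitrary size}\label{sec_large}

\begin{proof}[Proof of Theorem \ref{thm_large}]
(i) With the notation of Section \ref{sec_construction}, let
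\[
\mathcal O_n=\bigcup_{i\le n}\{v\in C^3(\T^2):\|v-v_{n,i}\|_\infty<\kappa_n\}.
\]
For each $k$, the set $\bigcup_{n\ge k}\mathcal O_n$ is open and meets every $\mathcal U_i$. By Baire's theorem, the functions that lie in infinitely many $\mathcal O_n$ form a dense $G_\delta$ subset of $C^3(\T^2)$.

Let $v$ be such a function. It belongs to $\cK_{n+1}$ for all large $n$. By (f) and \eqref{eq_main}, for infinitely many $n$,
\[
|Z(v)\setminus\cB(v)|\le|Z(v)\setminus S(T_n,v)|+|S(T_n,v)\setminus\cB(v)|\le\frac1n+2^{-n}\epsilon_* .
\]
The left side is therefore zero.

(ii) Let $v\in\cK$. Since $S(T_0,v)=I(v)$ and $\cB(v)\subset Z(v)$, the case $n=0$ of \eqref{eq_main} gives $|I(v)\setminus Z(v)|\le\epsilon_*$. Since $\dist(T,\id)<\kappa_0$, estimate \eqref{eq_first} gives $|Z(v)\setminus I(v)|<\epsilon_*$.
\end{proof}

\end{document}
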